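\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem*{coro}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}\newcommand{\A}{\mathbf A}\newcommand{\OO}{\mathcal O}
\newcommand{\n}{\mathfrak n}\newcommand{\m}{\mathfrak m}\newcommand{\z}{\mathfrak z}
\newcommand{\Cl}{\mathrm{Cl}}\newcommand{\vol}{\mathrm{vol}}\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ba}{\mathbf a}\newcommand{\one}{\mathbf 1}\newcommand{\bks}{\backslash}
\newcommand{\rT}{\mathrm T}\newcommand{\cT}{\mathcal T}\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}\newcommand{\cG}{\mathcal G}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

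\title{Heights of Heegner points with values in ray class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a Hilbert newform of parallel weight $2$ and sign $-1$ which comes from a Shimura curve. We prove a Gross--Zagier formula for its Mazur--Tate elements: the first derivative of the element of conductor $\n$ is given by the height of a Heegner point, taken with values in the ray class group modulo $\n$. The formula holds for all squarefree $\n$ prime to the level, after multiplication by one integer independent of $\n$. It also holds in conductor $\n p^\infty$ for every ordinary $p$, where the case $\n=1$ is the $p$-adic Gross--Zagier formula.

Unlike $p$-adic heights, these heights can be proved not to vanish. We deduce that in analytic rank one, and up to the same integer, the refined formula conjectured by Mazur and Tate is equivalent to the formula of Birch and Swinnerton-Dyer.
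\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The two sides of the formula proved in this paper lie in a ray class group of a totally real field. For the modulus $p^\infty$ it is the $p$-adic Gross--Zagier formula of Perrin-Riou \cite{PR} and Disegni \cite[Theorem B]{Di1}. Here the modulus may contain any number of further primes, and it need not involve $p$ at all.

\subsection*{The $L$-function of tame level $\n$}
Let $F$ be a totally real field of degree $g$. Let $f$ be a Hilbert newform over $F$ of parallel weight $2$, level $N$ and trivial character, whose Hecke eigenvalues $a_v$ generate the field $M\subset\C$. We treat two settings at once.
\begin{itemize}
\item[(T)] $R=\Z$ and $\Sigma=\emptyset$.
\item[(P)] $R=\Z_p$ for any prime $p$, and $\C$ is identified with $\overline\Q_p$. The set $\Sigma$ is any set of primes $v\mid p$, $v\nmid N$, at which $a_v$ is a unit. We write $X^2-a_vX+q_v=(X-\alpha_v)(X-\beta_v)$ with $\alpha_v$ a unit.
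\end{itemize}
Let $\OO\subset\C$ be the ring generated by $R$, $\OO_M$ and the $\alpha_v$. We also write $\Sigma$ for the product of its primes. The letter $\n$ always denotes a squarefree ideal prime to $N\Sigma$. Put
$$\Cl(\m)=\A^\times/F^\times F_\infty^\times\prod_vU_v^{v(\m)},\qquad \cG_\n=\varprojlim_r\Cl(\n\Sigma^r)\otimes R .$$

\begin{theoA}\label{A}
There are a period $\Omega=\Omega_f\in\C^\times$ and elements $L_\n(f)\in\OO[[\cG_\n]]$ such that, for every character $\chi$ of finite order,
$$\chi(L_\n(f))=\tau(\chi)\prod_{v\mid\n\Sigma}e_v(\chi)\cdot\frac{L(f,\chi,1)}{\Omega}.$$
Here $\tau(\chi)$ is the Gauss sum of \S\ref{s12}. If $\chi_v$ is unramified and $\chi(v)=\chi_v(\varpi_v)$, then
$$e_v(\chi)=q_v\chi(v)^{-1}-a_v+\chi(v)\quad(v\mid\n),\qquad e_v(\chi)=\Big(1-\frac{\chi(v)}{\alpha_v}\Big)\Big(1-\frac1{\chi(v)\alpha_v}\Big)\quad(v\in\Sigma).$$
If $\chi_v$ has conductor $v^c$ with $c\ge1$, then $e_v(\chi)$ is $-1$, respectively $\alpha_v^{-c}$.
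\end{theoA}

Apart from the normalisation this is known \cite{MT2,Sp,BG}; in setting (T) the $L_\n(f)$ are Mazur--Tate elements. The \emph{derivative} $L'_\n(f)\in\cG_\n\otimes_R\OO$ is the image of $L_\n(f)$ under the map $\partial\colon\sum c_\gamma\gamma\mapsto\sum\gamma\otimes c_\gamma$. When $L(f,1)=0$ it is the class of $L_\n(f)$ in $I/I^2$, for $I$ the augmentation ideal.

\subsection*{Heights and the main theorem}
Heegner points exist under the following hypothesis, which holds if $g$ is odd or $N$ is not a square.
\begin{itemize}
\item[(H)] There is a CM extension $E_0/F$ such that $L(f_{E_0},s)$ has sign $-1$.
\end{itemize}
Under (H) there is an abelian variety $A/F$ attached to $f$, with an action of $\OO_M$. Call $P\in A(F)\otimes\OO_M$ an \emph{eigenvector} if the two actions of $\OO_M$ on it agree, and likewise for $Q\in A^\vee(F)\otimes\OO_M$. Put
$$\nu_\n=\nu_\n(f)=\prod_{v\mid\n}(q_v+1-a_v).$$
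Then $\nu_\n P$ reduces to zero modulo $\n$, and Mazur and Tate \cite{MT1,MT2} define a canonical height $\langle Q,\nu_\n P\rangle_\n\in\cG_\n\otimes_R\OO$. We recall it in \S\ref{s4}. The same construction, applied to $\log|\cdot|$, gives the N\'eron--Tate height $\langle Q,P\rangle_\infty$.

We write $x_\n\sim y_\n$ if there is an integer $C\ge1$ such that $Cx_\n=Cy_\n$ \emph{for all $\n$}. Denominators independent of $\n$ are allowed on both sides, since $C$ can clear them.

\begin{theoA}\label{B}
Assume {\rm(H)}, and that $L(f,s)$ has sign $-1$. In both settings {\rm(T)} and {\rm(P)} the following hold.
\begin{enumerate}
\item If $L'(f,1)=0$, then $L'_\n(f)\sim0$.
\item If $L'(f,1)\ne0$, let $P$ and $Q$ be eigenvectors of infinite order, for instance Heegner points. Then $\mathcal L=L'(f,1)/(\Omega\langle Q,P\rangle_\infty)$ lies in $M^\times$, and
$$L'_\n(f)\ \sim\ \mathcal L\cdot\prod_{v\in\Sigma}\Big(1-\frac1{\alpha_v}\Big)^2\cdot\langle Q,\nu_\n P\rangle_\n .$$
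\end{enumerate}
\end{theoA}

In setting (T) this says that for all but finitely many primes $\ell$, the $\ell$-primary parts of the two sides are equal for every $\n$.

To put the theorem in the usual Gross--Zagier form, let $E_0$ be any field as in (H) which is unramified at $\Sigma$, with quadratic character $\varepsilon$. After exchanging $f$ with its twist $f_\varepsilon$, we may assume that $f$ has sign $-1$. For $\n$ prime to the discriminant put $L_\n(f_{E_0})=L_\n(f)L_\n(f_\varepsilon)$. Let $z$ and $z^\vee$ be the Heegner points on $A$ and $A^\vee$ attached to $E_0$ and to a pair of test vectors. The complex formula \cite{GZ,Zh1,YZZ} reads $L'(f_{E_0},1)/\Omega_f\Omega_{f_\varepsilon}=\kappa\,\langle z^\vee,z\rangle_\infty$, with an explicit $\kappa\neq0$.

\begin{coro}
With the same constant $\kappa$,
$$L'_\n(f_{E_0})\ \sim\ \kappa\prod_{v\in\Sigma}\Big(1-\frac1{\alpha_v}\Big)^2\Big(1-\frac{\varepsilon(v)}{\alpha_v}\Big)^2\,\langle z^\vee,\nu_\n(f)\nu_\n(f_\varepsilon)z\rangle_\n .$$
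\end{coro}

Take $\n=1$, let $\Sigma$ consist of all the primes above $p$, and apply a homomorphism $\cG_1\to\Z_p$. The integer $C$ cancels, and we recover \cite[Theorem B]{Di1} without its assumptions that $p$ and the discriminant are odd and that the primes above $p$ are principal and split. This case is also covered by \cite{Di2,Di3,Di4}. What is new is the formula for $\n\ne1$, and its uniformity in $\n$.

\subsection*{Applications to the conjecture of Birch and Swinnerton-Dyer}
To pass from a simple zero of the complex $L$-function to one of the $p$-adic $L$-function, \cite[Theorem C]{Di1} has to assume that the $p$-adic height does not vanish. For tame heights we prove the non-vanishing. The next two results are in setting (T).

\begin{theoA}\label{C}
Let $f$ be as in Theorem \ref{B}.
\begin{enumerate}
\item $L(f,s)$ has a simple zero at $s=1$ if and only if the orders of the elements $L'_v(f)$ are unbounded as $v$ ranges over the primes.
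\item Suppose that $A$ is an elliptic curve and $L'(A,1)\ne0$. Let $P$ generate $A(F)$ modulo torsion, let $\Omega_A$ be the period of Birch and Swinnerton-Dyer (discriminant factor included), and put $B_A=|\mathrm{Sha}(A/F)|\prod_vc_v/|A(F)_{\rm tors}|^2$. Then $L'(A,1)=\Omega_AB_A\langle P,P\rangle_\infty$ if and only if $\Omega/\Omega_A$ is rational and
$$\frac{\Omega}{\Omega_A}\,L'_\n(f)\ \sim\ B_A\,\langle P,\nu_\n P\rangle_\n .$$
\end{enumerate}
\end{theoA}

Up to the integer $C$, the last relation is the rank one case of the refined conjecture of Mazur and Tate \cite[Conjecture 4]{MT2}, transposed from $\Q$ to $F$.

\begin{theoA}\label{D}
Let $A/F$ be a modular elliptic curve of analytic rank one satisfying {\rm(H)}. For every large prime $p$, there is a set of primes $v$ of positive density such that $F$ has a cyclic extension $F'$ of degree $p$ and conductor $v$ over which $A$ still has analytic rank one.
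\end{theoA}

\subsection*{Plan of the proof}
We choose a CM field $E$, with character $\eta$, such that $L(f_\eta,1)\ne0$. In Part 1 we intersect two modular symbols on a Hilbert modular variety whose level does not depend on $\n$. This expresses $L_\n(f)L(f_\eta,1)$ as a finite sum of orbital integrals with bounded denominators. It is a topological form of Jacquet's relative trace formula \cite{Ja}. The idea of comparing the derivative of such a formula with heights is due to W.~Zhang \cite{ZhW}; see \cite{DZ} for a $p$-adic version.

In Part 2 we compute heights on a Shimura curve, also of fixed level. The treatment of bad places adapts ideas of \cite{Zh2,YZZ}, and at $\Sigma$ we use Perrin-Riou's norm argument \cite{PR}. The new phenomenon occurs at the primes $v\mid\n$ which are inert in $E$. There the local terms do not vanish, and Gross's formula \cite{Gr} for the valuation of the distance between two CM points is not enough: we need the leading coefficient of that distance. We read it off from the period map of Gross and Hopkins, and find that it matches the derivative of an orbital integral in $F_v^\times/U_v^1$ (Lemmas \ref{good} and \ref{afl}).

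\subsection*{Perspective}
The closest earlier result is due to Burns, Kurihara and Sano \cite{BKS}. For elliptic curves over $\Q$, they use Kato's Euler system to deduce the $p$-part of the Mazur--Tate formula from the conjectures of Birch--Swinnerton-Dyer and Perrin-Riou, and they obtain unconditional cases in rank one. They assume, among other things, that the Galois action on $A[p]$ is surjective and that $p\nmid\nu_\n$. We use no zeta elements, we allow any $F$, and we have no condition on $\nu_\n$. On the other hand their excluded primes are explicit, and ours are not. Orders of vanishing are studied in \cite{BG,BH}, and the anticyclotomic analogue in \cite{Da,CS}. Tame congruences were used to prove non-vanishing of twists over $\Q$ by Kriz and Nordentoft \cite{KN}. The $p$-adic formula has been extended in another direction, to non-ordinary primes, in \cite{Ko,BN}.

One would like to have Theorem \ref{B} with $C=1$, for suitably normalised periods and points. We do not prove this. Our argument divides by $L(f_\eta,1)$ and by the moduli of congruences between $f$ and other forms of a fixed level, and in a finite group these divisions lose information.

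\subsection*{Notation}
\begin{itemize}
\item $\A$ and $\A^\infty$ are the ad\`eles and finite ad\`eles of $F$. A place $v$ is finite unless we say otherwise; $\OO_v,k_v,q_v,\varpi_v$ are as usual, $d_v$ generates the different, $U_v^0=\OO_v^\times$ and $U_v^n=1+\varpi_v^n\OO_v$. A superscript removes a place or a set of places.
\item $\psi$ is the standard character of $\A/F$, equal to $e^{2\pi ix}$ at the real places.
\item Quotients of $F_v^\times$ are written additively. The class of $y$ is $[y]$, and the corresponding element of the group ring is $\delta_y$.
\item $G=\mathrm{PGL}_2$, $K_v^\circ=G(\OO_v)$, $\ba(y)=\mat y001$, $\mathbf n(u)=\mat1u01$ and $w=\mat0110$.
\item $\sigma$ is the automorphic representation of $G(\A)$ generated by $f$, and $\rT(v^n)$ is the usual Hecke operator, with eigenvalue $a(v^n)$ on $f$. We put $\rT(v^{-1})=0$.
\item $\m=\n\Sigma^r$ with $r\ge2$.
\item A \emph{lattice} is a finitely generated $\OO$-submodule $V\subset\C$. We put
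$$\mathbf G=\varinjlim_V\prod_\m\big(\Cl(\m)\otimes V\big)=\Big(\prod_\m\Cl(\m)\otimes R\Big)\otimes_R\C .$$
For families with coefficients in $\OO$, the relation $\sim$ is equality in this vector space. All our quantities will have coefficients in one lattice, independent of $\m$ and of $v$, which we enlarge finitely many times.
\end{itemize}

\part{$L$-function and analytic kernel}

\section{Modular symbols}

\subsection{Cycles}
For a compact open subgroup $K'\subset G(\A^\infty)$ let
$$Y=G(F)\bks(\C-\R)^g\times G(\A^\infty)/K',$$
with its complex orientation. Let $h\in G(\A^\infty)$ and let $\chi$ be a Hecke character of finite order. Choose a compact open $U\subset\ker\chi$ with $\ba(U)hK'=hK'$. Orient $F^\times\bks\A^\times/U$ by $\bigwedge dy/y$, weight it by $\vol(U)\chi(y)$, and push it forward by the proper map $y\mapsto[iy_\infty,\ba(y^\infty)h]$. This gives a locally finite $g$-cycle $\cC(\chi,h)$.

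At a real place let $W_2,W_{-2}$ be the Whittaker vectors of weights $\pm2$, with $W_{\pm2}(\ba(y))=|y|e^{-2\pi|y|}$ for $\pm y>0$. We attach differential forms to them by multiplying by $dz/iy$ and $-d\bar z/iy$. For $W$ in the Whittaker model of $\sigma^\infty$, let $\omega^\pm(W)$ be the $g$-form on $Y$ attached to $W\otimes(W_2\pm W_{-2})^{\otimes g}$. If $\chi(-1)=\pm1$ at every real place, Hecke's integral gives
\begin{equation}\label{hecke}
\int_{\cC(\chi,h)}\omega^\pm(W)=\pi^{-g}\prod_vZ(h_vW_v,\chi_v),\qquad Z(W_v,\chi_v)=\int_{F_v^\times}W_v(\ba(y))\chi_v(y)\,d^\times y,
\end{equation}
the product being defined by analytic continuation. The cycle is orthogonal to the other $2^g-1$ sign components of the $\sigma$-part of the cohomology.

\subsection{Proof of Theorem \ref{A}}\label{s12}
In this subsection $\vol(U_v^0)=1$. For $n\ge1$ put $\gamma_n=\mat{\varpi_v^n}101$ and $\phi_{v,n}=[U^0_v:U^n_v]\,\one_{\gamma_nK^\circ_v}$. Define
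$$\phi'_{\m,v}=(q_v-1)\one_{\ba(\varpi_v)K_v^\circ}-\phi_{v,1}\quad(v\mid\n),\qquad \phi'_{\m,v}=\alpha_v^{-r}(\phi_{v,r}-\beta_v\phi_{v,r-1})\quad(v\in\Sigma),$$
and let $\phi'_{\m,v}=\one_{K_v^\circ}$ for $v\nmid\m$. If $\chi_v$ has conductor $v^c$ with $c\ge0$, put
$$\tau_v(\chi)=\sum_{u\in U_v^0/U_v^c}(\psi_v\chi_v)(u/d_v\varpi_v^c),\qquad \tau(\chi)=\prod_v\tau_v(\chi).$$
Let $W$ be the newvector, with $W_v(\ba(\varpi_v^k/d_v))=a(v^k)q_v^{-k}$. For $v\mid\m$ we have
\begin{equation}\label{zeta}
\sum_{h\in G(F_v)/K_v^\circ}\phi'_{\m,v}(h)Z(hW_v,\chi_v)=\tau_v(\chi)e_v(\chi)L_v(f,\chi,1).
\end{equation}
Indeed, if $v\mid\n$ and $\chi_v$ is unramified, use that the cosets of $\rT(v)$ are those of $\ba(\varpi_v^{\pm1})$ and of the $\ba(u)\gamma_1$, $u\in k_v^\times$. In the other cases use $W_v(\ba(y)\gamma_n)=\psi_v(y)W_v(\ba(y\varpi_v^n))$. For $v\in\Sigma$, the identity $a(v^k)-\beta_va(v^{k-1})=\alpha_v^k$ turns the left-hand side into the Gauss integral
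$$(1-q_v^{-1})\int_{v(d_vy)\ge-r}\psi_v(y)(\alpha_v/q_v)^{v(d_vy)}\chi_v(y)\,d^\times y .$$

Take $K'=K_0(N)$. By multiplicity one, there is an $\Omega$ such that $\omega^+(W)/\Omega$ comes from $H^g_c(Y,\OO_M)$. Define $L_\m\in\C[\Cl(\m)]$ by letting $\chi(L_\m)$ be the integral of this class over $\sum_h\prod_{v\mid\m}\phi'_{\m,v}(h_v)\cdot\cC(\chi,h)$. We may take $U=\prod U_v^{v(\m)}$, and then the weights $\vol(U)\prod\phi'_{\m,v}(h_v)$ lie in $\OO$. Hence $L_\m\in\OO[\Cl(\m)]$. By \eqref{hecke} and \eqref{zeta} it has the required values. These do not depend on $r$, so the $L_\m$ define $L_\n(f)$.\qed

\section{Orbital integrals}

From now on $f$ is as in Theorem \ref{B}.

\subsection{The auxiliary field}
By Friedberg and Hoffstein \cite[Theorem B]{FH}, if some quadratic twist with prescribed components at finitely many places has sign $+1$, then one such twist has non-zero central value. So there is a CM extension $E/F$, with character $\eta$, which agrees with $E_0$ at the primes dividing $N$, is split at $\Sigma$, and has $L(f_\eta,1)\ne0$. The signs $\epsilon_v=\eta_v(-1)\epsilon(\frac12,\sigma_v)\epsilon(\frac12,\sigma_v\otimes\eta_v)$ equal $1$ if $v\nmid N$ or $v$ splits, and
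\begin{equation}\label{incoh}
\prod_v\epsilon_v=(-1)^{g-1}.
\end{equation}

Let $\mathbf B_v=E_v\oplus E_vj_v$ be the quaternion algebra with $\eta_v(j_v^2)=\epsilon_v$, where $j_v^2=1$ if $\epsilon_v=1$. Put $H_v=\mathbf B_v^\times/F_v^\times$, and let $T$ be the torus $E^\times/F^\times$. At split places we identify $(H_v,T_v)$ with $(G(F_v),\ba(F_v^\times))$. Let $\sigma_v^H$ be the Jacquet--Langlands transfer of $\sigma_v$. By the theorem of Tunnell and Saito \cite[Theorem 1.3]{YZZ}, $\sigma^H_v$ has a line of $T_v$-invariant linear forms, and the transfer to the other inner form has none.

Fix a finite set $S$ of primes containing $\Sigma$, the divisors of $2N$, the primes ramified in $E$ or over $\Q$, and some non-split prime $v_0$. For inert $v\notin S$ we identify $H_v$ with $G(F_v)$ so that $K_v^\circ$ is the image of $(\OO_{E_v}+\OO_{E_v}j_v)^\times$. Let $H$ be the restricted product of the $H_v$.

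On $F_v$, $E_v$ and the quaternion algebras we take the self-dual measures. On their unit groups we take $dy/|y|$, $dz/|Nz|$ and $db/|\mathrm{Nrd}\,b|^2$, and on $T_v$, $G(F_v)$, $H_v$ the quotient measures. For $v\notin S$ we rescale the measures on $F_v^\times$ and $T_v$ so that the maximal compact subgroups have volume $1$. We keep $\vol(K_v^\circ)=\zeta_v(2)^{-1}$.

\subsection{Matching}
Put $x\mat abcd=bc/ad$ on $G(F_v)$, and $x(b_1+b_2j_v)=j_v^2Nb_2/Nb_1$ on $H_v$. An element is \emph{regular} if $x\ne0,\infty$. The regular double cosets under $\ba(F_v^\times)$ are free orbits, represented by the $\mat1x11$ with $x\ne0,1$. Those of $H_v$ under $T_v$ are free orbits too, with one representative $b_x$ for each $x\ne0,1$ such that $\eta_v(x)=\epsilon_v$. On both groups the Haar measure is $dt_1\,dt_2\,dx/|1-x|^2$ in these coordinates. For test functions $\phi'$ on $G(F_v)$ and $\phi$ on $H_v$ define
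\begin{align*}
\mathbf O_v(x,\phi')&=\iint\phi'\big(\ba(y_1)^{-1}\mat1x11\ba(y_2)\big)\,\eta_v(y_2)\,\delta_{y_1}\,d^\times y_1d^\times y_2\ \in\C[F_v^\times/U_v^{v(\m)}],\\
O_v(x,\phi)&=\iint\phi(t_1^{-1}b_xt_2)\,dt_1dt_2,
\end{align*}
with $O_v(x,\phi)=0$ if $\eta_v(x)\ne\epsilon_v$. In the first integral, $y_1=c/a$ and $y_2=c/d$ in terms of the entries of the argument. Let $O_v(x,\phi')$ be the augmentation of $\mathbf O_v(x,\phi')$. We say that $\phi'$ \emph{matches} $\phi$ if $O_v(x,\phi')=O_v(x,\phi)$ for all $x$.

Put $\cT_{v,n}=\rT(v^n)-2\rT(v^{n-1})+\rT(v^{n-2})$ and $\cT_\m=\prod_v\cT_{\m,v}$, where $\cT_{\m,v}=1$ for $v\nmid\m$ and
$$\cT_{\m,v}=q_v+1-\rT(v)\quad(v\mid\n),\qquad\cT_{\m,v}=\alpha_v^{-r}(\cT_{v,r}-\beta_v\cT_{v,r-1})\quad(v\in\Sigma).$$
The eigenvalue of $\cT_\m$ on $f$ is $\nu_\n\prod_{v\in\Sigma}(1-\alpha_v^{-1})^2$. We view Hecke operators as bi-$K_v^\circ$-invariant functions. Counting vertices on the tree gives
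\begin{equation}\label{tree}
\int\phi_{v,n}(\ba(y)h)\,d^\times y=\int\cT_{v,n}(\ba(y)h)\,d^\times y:
\end{equation}
both sides are $\vol(U_v^0)$ if $hK_v^\circ$ is at distance $n$ from the standard apartment, and zero otherwise.

For $v(x)$ odd, let $x^*$ be whichever of $x^{\pm1}$ has positive valuation, and put $m(x)=(v(x^*)+1)/2$.

\begin{lemm}\label{good}
If $v\notin S$ or $v\in\Sigma$, then $\phi'_{\m,v}$ matches $\cT_{\m,v}$. If $v\notin S$ is inert and $v(x)$ is odd, then
$$-\partial\mathbf O_v(x,\phi'_{\m,v})=\begin{cases}m(x)[\varpi_v]&\text{in }F_v^\times/U_v^0,\text{ if }v\nmid\n,\\ (q_v-1)m(x)[\varpi_v]+[x^*]&\text{in }F_v^\times/U_v^1,\text{ if }v\mid\n.\end{cases}$$
\end{lemm}

\begin{proof}
For split $v$ the matching follows from \eqref{tree}. Let $v$ be inert, and put $k=v(x)$, $i=v(y_2)$ and $e=v(1-x)-\min(k,0)\ge0$. The argument of $\phi'$ has rows $r_1=y_1^{-1}(y_2,x)$ and $r_2=(y_2,1)$. It lies in $\gamma_nK_v^\circ$, for $n\geq0$, if and only if
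$$\|r_1\|=\|r_2\|,\qquad|\det|=q_v^{-n}\|r_2\|^2,\qquad\|r_1-r_2\|\le q_v^{-n}\|r_2\| .$$
The first condition says $v(y_1)=\min(i,k)-\min(i,0)$. The second then says that $i$ is at distance $n-e$ from the interval with endpoints $0$ and $k$.

For $n=0$ we get $\mathbf O_v(x,\one_{K_v^\circ})=0$ unless $e=0$. In that case its image modulo $U_v^0$ is $\sum_{i=0}^k(-1)^i\delta_{\varpi^i}$ if $k\ge0$, and $\sum_{i=k}^0(-1)^i\delta_{\varpi^{k-i}}$ if $k<0$. For even $k$ the augmentation is $1$. For odd $k$ it is $0$, and the derivative is $-m(x)[\varpi_v]$. Passing to $(q_v-1)\one_{\ba(\varpi_v)K_v^\circ}$ translates this sum and replaces each term by the sum of its $q_v-1$ lifts modulo $U_v^1$. For odd $k$ the derivative becomes $-(q_v-1)m(x)[\varpi_v]$.

Now let $n=1$. If $e=1$, then $i=k=0$ and $y_1\in U_v^1$. If $e=0$, then either $i=\min(k,0)-1$ and $y_1\in U_v^1$, or $i=\max(k,0)+1$ and $y_1\in xU_v^1$. Hence $\mathbf O_v(x,\phi_{v,1})$ is $0$ for $e>1$, is $\delta_1$ for $e=1$, and is
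$$-(-1)^{\min(k,0)}\delta_1-(-1)^{\max(k,0)}\delta_x$$
for $e=0$. The last element has augmentation $-2$ for even $k$. For odd $k$ it has augmentation $0$ and derivative $[x^*]$.

On $H_v$ the integer $k$ is even, and $e$ is the valuation of the reduced norm of a primitive representative. So $K_v^\circ$ and the double coset of $\rT(v)$ are the loci $e=0$ and $e=1$. Thus $\one_{K_v^\circ}$ matches $1$ and $\phi_{v,1}$ matches $\rT(v)-2$, and the lemma follows.
\end{proof}

\subsection{Test functions at the bad places}
Let $v\in S$. Pair the Whittaker model with itself by $(W,W')=\int W(\ba(y))W'(\ba(-y))\,d^\times y$. Summing over dual bases, put
$$I_v(\phi',\chi_v)=\sum_WZ(\sigma_v(\phi')W,\chi_v)Z(W^\vee,\eta_v),\qquad J_v(\phi)=\sum_\varphi\int_{T_v}(\sigma_v^H(t)\sigma_v^H(\phi)\varphi,\varphi^\vee)\,dt .$$
Let $\lambda_v=\epsilon_v\eta_v(-1)\epsilon(\frac12,\eta_v,\psi_v)$. The root number of $\eta$ is $1$, and its factor at each real place is $i$. So \eqref{incoh} gives
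\begin{equation}\label{lambda}
\prod_{v\in S}\lambda_v=-i^{-g}.
\end{equation}

\begin{lemm}\label{bad}
For $v\in S$ there are matching functions $\phi'_v$ and $\phi_v$ with $I_v(\phi_v',1)=\lambda_vJ_v(\phi_v)\ne0$. They can be taken supported in the regular sets if $v$ is non-split, and equal to $\one_{K_v^\circ}$ if $v\in\Sigma$.
\end{lemm}

\begin{proof}
If $v$ splits, then $\lambda_v=1$ and $I_v(\cdot,1)=J_v$ by Fubini's theorem. This distribution is non-zero, and for $v\in\Sigma$ it is non-zero on $\one_{K_v^\circ}$.

Let $v$ be non-split, and drop it from the notation. Choose $m\in C_c^\infty(F^\times)$ with $\int m\,du=0$ and $\int m\eta\,du=1$. Then $\hat m\in C_c^\infty(F^\times)$, so there is a Whittaker vector $W_0$ with $W_0(\ba(y))=\hat m(y)\eta(-y)$. It satisfies
$$\int m(u)Z(\mathbf n(-u)W,\eta)\,du=(W_0,W)\quad\text{for all }W.$$
Let $\mu$ be a test function of integral $1$, supported in the part $c\ne0$ of a small neighbourhood of the identity. Put $\phi^\circ(h)=\int\mu(h\,\mathbf n(-u))m(u)\,du$. Its support is regular, and $x$ is small on it. Since $\sigma(\mu)W_0=W_0$, Tate's local functional equation gives
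$$I(\phi^\circ,1)=Z(W_0,1)=\eta(-1)\gamma(1,\eta,\psi)=\tfrac12\eta(-1)\epsilon(\tfrac12,\eta,\psi)\vol(T).$$
For $h=h_0\mathbf n(u)$ with $h_0\in\mathrm{supp}\,\mu$ and $u\in\mathrm{supp}\,m$, the sign $\eta(c/d)$ does not depend on $u$, while $\eta(x)\eta(c/d)=\eta(b/a)=\eta(u)$. Therefore
$$\int O(x,\phi^\circ)\,dx=0,\qquad\int O(x,\phi^\circ)\eta(x)\,dx=1 .$$

Put $\phi'(h)=\phi^\circ(h)+\epsilon\,\phi^\circ(whw)$. Conjugation by $w$ preserves $x$ and multiplies $\eta(c/d)$ by $\eta(x)$. Hence $O(x,\phi')=(1+\epsilon\eta(x))O(x,\phi^\circ)$. This function is supported on $\eta(x)=\epsilon$ and has integral $\epsilon$. By the local functional equation, $w$ acts on $Z(\cdot,1)$ by $\epsilon(\frac12,\sigma)$ and on $Z(\cdot,\eta)$ by $\eta(-1)\epsilon(\frac12,\sigma\otimes\eta)$. So $I(\phi',1)=2I(\phi^\circ,1)$.

The function $\phi(b)=\vol(T)^{-2}O(x(b),\phi')$ matches $\phi'$. It is bi-$T$-invariant and supported close to $T$, so it acts on the $T$-fixed line of $\sigma^H$ by $\int\phi=\epsilon$. Thus $J(\phi)=\epsilon\vol(T)$.
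\end{proof}

\section{The analytic kernel}

\subsection{Choices}\label{s31}
Fix the functions of Lemma \ref{bad}. For non-split $v\in S$ put $\phi''_v=v(c/a)\cdot\phi'_v$. Fix compact open subgroups $K'=\prod K'_v\subset G(\A^\infty)$ and $K=\prod K_v\subset H$ under which these functions are right invariant. We take them equal to $K_v^\circ$ for $v\notin S-\Sigma$, and torsion-free at $v_0$.

Let $\mathbf T$ be the ring generated by the $\rT(v)$ for split $v\notin S$. The forms $f$ and $f_\eta$ have opposite signs, so they are distinct, and the Galois representation of $f$ stays irreducible over $E$. By Chebotarev's theorem, the only weight two eigensystems, cuspidal or Eisenstein, which agree with $f$ on $\mathbf T$ are those of $f$ and $f_\eta$.

Choose a split prime $v_1\notin S$ which is trivial in the finite group $\A^{\infty\times}/F_+^\times(\A^{\infty\times})^2\,\mathrm{Nrd}(K)$. The operator $\theta_0=\rT(v_1)-q_{v_1}-1$ has a non-zero eigenvalue on $f$. Below we shall meet finitely many finite-dimensional $\mathbf T\otimes\C$-modules, which depend only on the choices made so far. Fix $\theta_1\in\mathbf T\otimes\C$ which acts on each of them as $\theta_0^{-1}$ on the generalised eigenspace of $f$, and as zero on the other generalised eigenspaces. Put $\theta=\theta_0\theta_1$.

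\emph{Until \S\ref{s72}, $\n$ is prime to $S$ and to the primes occurring in $\theta$.} Let $\phi'_\m$ be the function on $G(\A^\infty)$ with components $\phi'_v$ at $S-\Sigma$, $\theta^2$ at the primes occurring in $\theta$, and $\phi'_{\m,v}$ elsewhere. The \emph{analytic kernel} is
$$\Phi_\m=\sum_{x\in F,\ x\text{ totally negative}}\mathbf O(x,\phi'_\m)\ \in\C[\Cl(\m)],\qquad\mathbf O=\prod_v\mathbf O_v .$$
The sum is finite, because $1/(1-x)=ad/(ad-bc)$ has bounded denominator and lies in $(0,1)^g$. The local factors have integer coefficients, except at a fixed finite set of places where their coefficients lie in a fixed lattice. So the coefficients of $\Phi_\m$ lie in a lattice independent of $\m$.

\subsection{Spectral expansion}

\begin{prop}\label{spec}
We have $\Phi_\m=\Xi\cdot L_\m$, where $\Xi\in\C[\prod_{v\in S-\Sigma}F_v^\times/U_v^0]$ is independent of $\m$ and has augmentation
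$$\xi=\frac{(2\pi i)^g}2\cdot\frac{\Omega\,L^S(f_\eta,1)}{L^S(1,\sigma,\ad)}\prod_{v\in S}\frac{I_v(\phi'_v,1)}{L_v(f,1)}\ne0 .$$
The factorisation holds, with another $\Xi$, if one $\phi'_v$ is replaced by $\phi''_v$.
\end{prop}

\begin{proof}
Let $\chi$ be a character of $\Cl(\m)$. On the manifold $Y$ of level $K'$ we intersect the cycles
$$\cC_1=\sum_{h\in G(\A^\infty)/K'}\phi'_\m(h)\,\cC(\chi,h),\qquad\cC_2=\cC(\eta,1).$$
Put $s=(-1)^{g(g-1)/2}$.

\emph{Intersection points.} They come from $\gamma\in G(F)$ and id\`eles $y_1,y_2$ such that $\gamma(iy_{2,\infty})=iy_{1,\infty}$ and the finite part of $\ba(y_1)^{-1}\gamma\,\ba(y_2)$ lies in the support of $\phi'_\m$. The condition at $v_0$ makes $\gamma$ regular, so we may take $\gamma=\mat1x11$. At a real place, the geodesics from $0$ to $\infty$ and from $x$ to $1$ meet only if $x<0$. They then cross once in each half-plane. Counted with the weight $\mathrm{sgn}(y_2)$, each crossing has sign $-1$. Unfolding gives
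$$\cC_1\cdot\cC_2=s(-2)^g\chi(\Phi_\m).$$

\emph{The boundary.} Let $\overline Y$ be the Borel--Serre compactification. Its boundary components map to $\mathbf P^1(F_{v_0})/K'_{v_0}$. Let $\partial_2$ be the union of those above the classes of $1$ and $w$, and let $\partial_1$ be the rest. Both are stable under $\mathbf T$. The ends of $\cC_2$ lie in $\partial_2$. Those of $\cC_1$ lie in $\partial_1$, because no matrix in the support of $\phi'_{v_0}$ has a zero entry. So $\cC_1\cdot\cC_2$ is the Lefschetz pairing of classes in $H_g(\overline Y,\partial_1)$ and $H_g(\overline Y,\partial_2)$. The homology of the boundary is Eisenstein. Because of the factor $\theta^2$, the class of $\cC_1$ therefore comes from the part of $H_g(Y,\C)$ belonging to $\sigma$ and $\sigma\otimes\eta$.

\emph{Periods.} The part of $\sigma\otimes\eta$ contributes nothing, as its periods over $\cC_2$ are multiples of $L(f,1)=0$. Hence
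$$\cC_1\cdot\cC_2=\sum_W\frac{\int_{\cC_1}\omega^+(W)\int_{\cC_2}\omega^-(W^\vee)}{\int_Y\omega^+(W)\wedge\omega^-(W^\vee)},$$
where $W$ and $W^\vee$ are spherical outside $S$ and run over dual bases at $S$. By \eqref{hecke} and \eqref{zeta}, the numerators add up to
$$\frac{\pi^{-2g}}{\vol(K'_S)}\,\Omega\,\chi(L_\m)\,L^S(f_\eta,1)\prod_{v\in\Sigma}\frac{I_v(\phi'_v,1)}{L_v(f,1)}\prod_{v\in S-\Sigma}\frac{\chi_v(d_v)I_v(\phi'_v,\chi_v)}{L_v(f,\chi,1)}.$$
The last factors are Laurent polynomials in the $\chi(v)$.

For the Tamagawa measure, the Petersson product is $2L^S(1,\sigma,\ad)/\zeta_F^S(2)$ times the product of the local pairings at $S$ and at infinity \cite[Proposition 2.1]{CST}. At a real place, $W_2+W_{-2}$ has self-pairing $1/8\pi^2$, the wedge product contributes $2i\,dx\,dy/y^2$, and the Haar measure pushes forward to $\pi\,dx\,dy/y^2$. So each denominator equals
$$2s\,(i/4\pi^3)^g\,L^S(1,\sigma,\ad)/\vol(K'_S).$$
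The resulting constant is $\frac s2(-4\pi i)^g$. Dividing by $s(-2)^g$ gives the proposition. The same proof applies to $\phi''_v$.
\end{proof}

\subsection{The derivative}
Let $O^v(x)$ be the augmentation of the product of the orbital integrals of $\phi'_\m$ away from $v$. By Lemmas \ref{good} and \ref{bad}, it is also the orbital integral on $H^v$ of the function with components $\phi_{v'}$ at $S-\Sigma$ and $\theta^2\cT_\m$ elsewhere. For inert $v\notin S$ put
$$\Phi'_{\m,v}=\sum_{x\text{ totally negative},\ v(x)\text{ odd}}O^v(x)\,\partial\mathbf O_v(x,\phi'_{\m,v}),$$
and put $\Phi'_{\m,v}=0$ for all other $v$.

\begin{prop}\label{deriv}
We have $\xi\,\partial L_\m=\sum_v\Phi'_{\m,v}$ in $\mathbf G$.
\end{prop}

\begin{proof}
As $L_\m$ has augmentation zero, Leibniz's rule gives
$$\xi\,\partial L_\m=\partial\Phi_\m=\sum_v\sum_xO^v(x)\,\partial\mathbf O_v(x).$$
For totally negative $x$ we have $\prod_{v'}\eta_{v'}(x)=(-1)^g$. By \eqref{incoh} there is a place $v'$ with $\eta_{v'}(x)\ne\epsilon_{v'}$, and there $O_{v'}(x)=0$. So $O^v(x)=0$ unless $\eta_v(x)\ne\epsilon_v$. This removes the split places, and gives $\Phi'_{\m,v}$ at the inert places outside $S$. For non-split $v\in S$ we have $\partial\mathbf O_v(x,\phi'_v)=O_v(x,\phi''_v)[\varpi_v]$. The coefficient of $[\varpi_v]$ in the sum over $x$ is then the augmentation of the kernel built from $\phi''_v$, which is zero by Proposition \ref{spec}.
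\end{proof}

\part{Heights}

\section{Heights with values in ray class groups}\label{s4}

\subsection{Local splittings}
We recall the construction of \cite{MT1} and \cite[Chapter II]{MT2}. In this subsection $A$ is any abelian variety over $F$ with good reduction at $\m$. A point $Q\in A^\vee(F)$ defines an extension $Y_Q$ of $A$ by $\mathbf G_m$, which extends to an extension $\cY$ of the identity component of the N\'eron model. Let $\widehat\cY$ be its formal group. We define homomorphisms $\rho_v$, which on $F_v^\times$ are the natural maps.
\begin{enumerate}
\item For $v\nmid\m$, the map $\rho_v\colon F_v^\times\cY(\OO_v)\to F_v^\times/U_v^0$ is trivial on $\cY(\OO_v)$.
\item For $v\mid\n$, the map $\rho_v\colon F_v^\times\widehat\cY(\OO_v)\to F_v^\times/U_v^1$ is trivial on $\widehat\cY(\OO_v)$.
\item For $v\in\Sigma$, let $A^\mu\subset\widehat A$ and $\cY^\mu\subset\widehat\cY$ be the maximal formal tori. By Weil's bound, Frobenius does not have the eigenvalue $1$ on the characters of $A^\mu$. So there is a unique $\rho_v\in\mathrm{Hom}_{\OO_v}(\cY^\mu,\widehat{\mathbf G}_m)\otimes\Q$ which is the identity on $\widehat{\mathbf G}_m$. We extend it to $F_v^\times\cY^\mu(\OO_v)$.
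\end{enumerate}
In our cases $A$ has endomorphisms $\rT(v)$, for $v\mid\m$, which reduce to Frobenius plus Verschiebung. Then $q_v+1-\rT(v)$ kills $A(k_v)$. For $v\in\Sigma$, the endomorphism $\rT(v)$ is topologically nilpotent on $\widehat A/A^\mu=\widehat\cY/\cY^\mu$, so $\rT(v)-a_v$ is invertible there. Hence, for every finite extension $L/F_v$ and every $y\in\widehat\cY(\OO_L)\otimes_{\Z_p}V$,
\begin{equation}\label{mu}
\text{if $\rT(v)-a_v$ kills the image of $y$ in $\widehat A(\OO_L)\otimes_{\Z_p}V$, then }y\in\cY^\mu(\OO_L)\otimes_{\Z_p}V .
\end{equation}

Let $P\in A(F)\otimes V$ satisfy $\rT(v)P=a_vP$ for $v\mid\m$, and let $y\in Y_Q(F)\otimes V$ lift $\nu_\n P$. After multiplication by an integer independent of $\n$, it lies in the domain of every $\rho_v$. We put
$$\langle Q,\nu_\n P\rangle_\n=\sum_v\rho_v(y).$$
This does not depend on the lift. It is bilinear and functorial in $A$, and we extend it linearly in $Q$. For $\n=1$ it gives the canonical $p$-adic height. Using the first splitting at all finite places, its analogue at infinity, and $\log|\cdot|_v$, one gets $\langle Q,P\rangle_\infty$. When $A$ is a Jacobian we identify it with its dual so that this pairing is positive.

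\subsection{Symbols on curves}
Let $X/F$ be a smooth proper curve. Let $D'$ and $D$ be divisors with disjoint supports, of degree zero on each geometric component. The fibre of $Y_{D'}$ over a line bundle $\mathcal F$ is the set of non-zero elements of the Deligne pairing $\langle\OO(D'),\mathcal F\rangle$. The element $s(D)=\langle1_{D'},1_D\rangle$ lifts the class of $D$. It is additive in $D$, and $s(\mathrm{div}\,h)=h(D')$. Put $(D',D)_v=\rho_v(s(D))$.

For $v\nmid\m$ we have $(D',D)_v=i_v(D',D)[\varpi_v]$, where $i_v$ is N\'eron's local intersection number. If $X$ has a smooth model at $v$ on which the supports stay disjoint, then $s(D)$ is integral. Its reduction then depends only on the reduced divisors, because the Deligne pairing commutes with base change.

\begin{lemm}\label{tame}
Let $v\mid\n$. Suppose that $X$ has a smooth model at $v$ on which $D$ reduces to the zero divisor. Choose a coordinate $u$ on each residue disc, and write $D'=\sum n_{P'}P'$ and $D=\sum n_PP$. Then, modulo principal units,
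$$(D',D)_v=\{D',D\}:=\sum n_{P'}n_P\,[u(P')-u(P)],$$
the sum being over the pairs $(P',P)$ which lie in the same disc.
\end{lemm}

\begin{proof}
We may extend scalars and assume $X$ connected. If $D$ avoids the discs which meet $D'$, then $s(D)$ lies in the formal group and both sides vanish. In general, lift a non-special effective divisor on the special fibre, of degree the genus and disjoint from the reduction of the support of $D'$, to a divisor $D_0$. Then $D+D_0$ is equivalent to an effective $D_1$ with the same reduction as $D_0$. The first case applies to $D_1-D_0$, so we may assume $D=\mathrm{div}\,h$. Since $D$ reduces to zero, we can scale $h$ so that it reduces to $1$. On each disc, Weierstrass preparation writes $h$ as $\prod(u-u(P))^{n_P}$ times a unit which reduces to $1$. Now evaluate at $D'$.
\end{proof}

The symbol $\{D',D\}$ makes sense for $D'$ of any degree. It does not depend on the coordinates, because $D$ has degree zero in each disc.

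\section{Heegner points on Shimura curves}

\subsection{The curve and its CM divisors}
Let $X/F$ be the Shimura curve of level $K$ attached to $H$, compactified if it has cusps, and let $J$ be its Jacobian. The operator $\theta_0$ sends every divisor to one of degree zero on each geometric component.

In the tower of these curves, the fixed points of $T(F)$ form an $F$-scheme. Its geometric points make up two orbits $\z T(\A^\infty)$ and $\z T(\A^\infty)j$, where $j=(j_v)$. The Galois group of $E$ acts on $\z$ through the reciprocity map \cite[\S3.1]{YZZ}. For $h\in H$ put
$$z(h)=\int_{T(F)\bks T(\A^\infty)}[\z th]\,dt,\qquad Z(h)=z(h)+z(jh).$$
Then $Z(h)$ is a divisor on $X$, with real coefficients, defined over $F$. With $\phi=\prod_{v\in S}\phi_v$, let
$$Z_1=\theta\sum_{h\in H_S/K_S}\phi(h)Z(h),\qquad Z_2=\theta\,Z(1).$$
The supports of $Z_1$ and $\cT_\m Z_2$ are disjoint, as $\phi_{v_0}$ has regular support.

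We use the following facts, for which see \cite{Ca}, \cite[\S5]{Zh2} and \cite[Chapter 8]{YZZ}.
\begin{itemize}
\item[(S1)] For $v\notin S-\Sigma$ the curve has a smooth model, on whose special fibre $\rT(v)$ is the sum of Frobenius and its transpose. So $(q_v+1-\rT(v))D$ reduces to the zero divisor whenever $D$ is defined over $F_v$.
\item[(S2)] Let $v$ be split. If $\z h_1$ and $\z h_2$ have the same reduction at level $K^vK_v^\circ$, then $h_1^v\in T(F)h_2^vK^v$. If $v\in S-\Sigma$, a finite cover of $X$ has a regular model, given by Drinfeld level structures, and $\mathbf T$ acts on the components of its special fibre by Eisenstein eigensystems.
\item[(S3)] Let $v$ be non-split. Let $H'\supset T$ be the adjoint group of the totally definite quaternion algebra over $F$ with $H'(\A^{v\infty})=H^v$; at $v$ it is the other inner form. Let $\mathcal M$ be the Lubin--Tate or Drinfeld space of level $K_v$, modulo the centre. There is a Hecke-equivariant open immersion
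$$H'(F)\bks\mathcal M\times H^v/K^v\longrightarrow X^{\rm an}$$
over the completed maximal unramified extension of $F_v$. It identifies $\z h$ with $[o(h_v),h^v]$, where $(b,h)\mapsto b\,o(h)$ is a continuous injection of $H'(F_v)\times^{T_v}H_v/K_v$ into $\mathcal M$. For $v\notin S$, the space $\mathcal M$ consists of two open discs, which give the supersingular residue discs.
\end{itemize}

\subsection{The complex formula}

\begin{prop}\label{complex}
The classes of $Z_1$ and $Z_2$ lie in the $\sigma$-part of $J(F)\otimes\C$. They vanish if $L'(f,1)=0$, and
$$\langle Z_1,Z_2\rangle_\infty=-2\,\xi\,L'(f,1)/\Omega .$$
\end{prop}

\begin{proof}
By Prasad \cite[Theorem 4]{Pr}, $j_v$ acts on the $T_v$-invariant linear form of $\sigma_v^H$ by $\epsilon_v\epsilon(\frac12,\sigma_v)$. By \eqref{incoh}, the product of these signs is minus the sign of $f$, hence $+1$. For $\sigma\otimes\eta$ it is $-1$. So the class of $\theta Z(h)$ is twice the $\sigma$-component of $z(h)$.

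Let $\varphi\colon J\to A$ and $\varphi^\vee\colon J\to A^\vee$ be viewed as vectors of $\sigma^H$, and let $\bar z$ be the average of the orbit $\z T(\A^\infty)$. With complete $L$-functions, \cite[Theorem 1.2]{YZZ} says
$$\langle\varphi^\vee\bar z,\varphi\bar z\rangle_\infty=\frac{\zeta_F(2)L'(\frac12,\sigma_E)}{4L(1,\eta)^2L(1,\sigma,\ad)}\prod_{v\le\infty}\frac{L(1,\eta_v)L(1,\sigma_v,\ad)}{\zeta_v(2)L(\frac12,\sigma_{E,v})}\int_{T_v}(t\varphi_v,\varphi_v^\vee)\,d^*t .$$
Here $d^*t$ gives $T(F)\bks T(\A)$ volume $2L(1,\eta)$. The pairing $(\varphi,\varphi^\vee)$ is the composite of $\varphi$ with the dual of $\varphi^\vee$, divided by the volume $\vol(X)$ for $dx\,dy/2\pi y^2$. Since the N\'eron--Tate pairing is non-degenerate, the Heegner points vanish if $L'(f,1)=0$.

We may take $d^*t=L(1,\eta_v)\,dt$ for $v\in S$, $d^*t=dt$ for $v\notin S$, and $d^*t$ of volume $2$ at the real places. Then $z(1)$ is $\bar z$ times $2^{1-g}L(1,\eta)/\prod_{v\in S}L(1,\eta_v)$. Each real place contributes $2L(1,\mathrm{sgn})=2/\pi$ once its $L$-factors are cancelled. As the Tamagawa number is $2$, we have $\vol(X)^{-1}=\frac14(4\pi^2)^g\vol(K_S)/\zeta_F^S(2)$. Summing over dual bases gives
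$$\langle Z_1,Z_2\rangle_\infty=4\cdot4^{-g}\Big(\frac2\pi\Big)^g\frac{(4\pi^2)^g}4\cdot\frac{L^{S\,\prime}(f,1)L^S(f_\eta,1)}{L^S(1,\sigma,\ad)}\prod_{v\in S}J_v(\phi_v).$$
The constant is $(2\pi)^g$. Now compare with the formula for $\xi$, using Lemma \ref{bad} and \eqref{lambda}.
\end{proof}

\section{Heights of Heegner points}

This section proves the following comparison.

\begin{prop}\label{local}
There is a lattice $V$ such that for all $\m$ and all $v$,
$$(Z_1,\cT_\m Z_2)_v=-2\,\Phi'_{\m,v}\quad\text{in }(F_v^\times/U_v^{v(\m)})\otimes V .$$
\end{prop}

\subsection{Split places outside $\Sigma$}
By (S2) and the regularity of $\phi_{v_0}$, the supports of the two divisors have disjoint reductions at every split place. If $v\notin S$ and $v\nmid\n$, this gives $i_v=0$. If $v\mid\n$, the symbol vanishes by (S1) and Lemma \ref{tame}. If $v\in S-\Sigma$, we pull back to the regular model of (S2). The operator $\theta$ kills the space of functions on its vertical components, so the closure of $Z_1$ has degree zero on each of them. Again $i_v=0$.

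\subsection{Non-split places in $S$}
For $h\in H_v$ and $b\in H'(\A^\infty)$ put $\iota_h(b)=[b_vo(h),b^v]$. Take $h_1\in\{1,j_v\}\cdot\mathrm{supp}\,\phi_v$ and $h_2\in\{1,j_v\}$. Then $h_1\notin T_vh_2K_v$, so the images of $\iota_{h_1}$ and $\iota_{h_2}$ are disjoint by (S3). Since N\'eron's symbol is continuous off the diagonal,
$$k(b_1,b_2)=i_v\big(\theta_0\iota_{h_1}(b_1),\,\theta_0\iota_{h_2}(b_2)\big)$$
is a locally constant function on the compact space $(H'(F)\bks H'(\A^\infty)/K^v)^2$. There are finitely many such functions. They lie in $\mathcal A\otimes\mathcal A$, where $\mathcal A$ is the finite-dimensional space of automorphic forms on $H'$ of level $K^v$ times some open subgroup at $v$.

Now $i_v(Z_1,\cT_\m Z_2)$ is a linear combination of periods over $T\times T$ of translates of the $(\theta_1\otimes\theta_1)k$. The space $\theta_1\mathcal A$ lies in the transfers of $\sigma$ and $\sigma\otimes\eta$ to $H'$. By the theorem of Tunnell and Saito, these have no $T_v$-invariant linear form. So $i_v(Z_1,\cT_\m Z_2)=0$.

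\subsection{Inert places outside $S$}
Write $q=q_v$ and $\varpi=\varpi_v$. The torus $T_v$ has one fixed point in each disc of $\mathcal M$, namely the canonical liftings $o=o(1)$ and $o'$. The normaliser of $T$ in $H'(F)$ exchanges them. Hence $Z(h)=\int[o+o',th]\,dt$ for $h\in H^v$. A regular $\gamma\in H'(F_v)$ has $v(x(\gamma))$ odd, and it preserves the two discs exactly when $v(x(\gamma))>0$.

\begin{lemm}\label{afl}
Let $\gamma\in H'(F_v)$ be regular, with $x=x(\gamma)$ of positive valuation. Then $\gamma o$ meets $o$ with multiplicity $m(x)$, and
$$\{\gamma o,\ (q+1)o-\rT(v)o'\}=(q-1)m(x)[\varpi]+[x]\quad\text{in }F_v^\times/U_v^1 .$$
\end{lemm}

\begin{proof}
We use the period map of Gross and Hopkins \cite[\S\S21--25]{GH}. Write the division algebra as $E_v\oplus E_v\Pi$ with $\Pi^2=\varpi$. In the standard coordinate $u$ on the disc, which vanishes at $o$, the map is $[\wp_0:\wp_1]$, where
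$$\wp_0=\lim\varpi^kl_{2k},\quad\wp_1=\lim\varpi^kl_{2k-1},\qquad l_{-1}=0,\quad l_0=1,\quad\varpi l_k=u^{q^{k-1}}l_{k-1}+l_{k-2}.$$
It extends to $\mathcal M$ and is constant on Hecke orbits. It is equivariant when $e\in E_v$ acts by $\mathrm{diag}(e,\bar e)$ and $\Pi$ by $(\wp_0,\wp_1)\mapsto(\wp_1,\varpi\wp_0)$. (The opposite convention replaces $\gamma$ by $\gamma^{-1}$, which does not change $x$.) On the disc $|u|^{q+1}\le|\varpi|$, the recursion gives
\begin{equation}\label{per}
\wp_0\equiv1+u^{q+1}/\varpi,\qquad\wp_1/u\equiv1
\end{equation}
modulo elements of absolute value less than $1$.

Write $\gamma=b_1+b_2\Pi$. The period of $\gamma o$ is $[1:e]$ with $e=\varpi\bar b_2/b_1\in E_v$, so that $Ne=\varpi x$. The point $\gamma o$ is rational over the completed maximal unramified extension, so $|u(\gamma o)|\le|\varpi|$. By \eqref{per}, $u(\gamma o)$ equals $e$ up to a principal unit. Its valuation is $m(x)$, which is Gross's formula. Since the norm on residue fields is the $(q+1)$-st power, we get moreover
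$$(q+1)[u(\gamma o)]=(q-1)m(x)[\varpi]+[\varpi x].$$

The divisor $\rT(v)o'$ consists of the $q+1$ quasi-canonical liftings of level one, which have $|u|^{q+1}=|\varpi|$ \cite[Proposition 5.3]{Gr}. Their period is that of $o'=\Pi o$, namely $[0:1]$. So they are the zeros of $\wp_0$ in the closed disc above. By \eqref{per}, the monic polynomial $\Lambda$ with these roots satisfies $\Lambda(u)/\varpi\equiv1+u^{q+1}/\varpi$. Hence $[\Lambda(u(\gamma o))]=[\varpi]$. The symbol is $(q+1)[u(\gamma o)]-[\Lambda(u(\gamma o))]$, as required.
\end{proof}

Let $\{\ ,\ \}$ denote the symbol of Lemma \ref{tame} if $v\mid\n$, and $[\varpi]$ times the intersection multiplicity otherwise. In both cases it is invariant under $H'(F_v)$. Put $\mathcal D=\cT_{\m,v}(o+o')$. By (S1), Lemma \ref{tame} and (S3), unfolding the two toric integrals gives
$$(Z_1,\cT_\m Z_2)_v=\sum_{\gamma\in T(F)\bks H'(F)/T(F)}O^v(x(\gamma))\,\{\gamma^{-1}(o+o'),\mathcal D\}.$$
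Only regular $\gamma$ occur, because of the condition at $v_0$. Up to the fixed coefficients of $\phi$ and $\theta$, and the volume of a fixed small open subgroup of $T(\A^\infty)$, the unfolding is a count of pairs of points. It is therefore valid for symbols with values in any abelian group, in a lattice independent of $\m$ and $v$.

The map $\gamma\mapsto x(\gamma)$ identifies the regular double cosets with the totally negative $x$ such that $v(x)$ is odd and $\eta_{v'}(x)=\epsilon_{v'}$ for $v'\ne v$. If $v(x)>0$, each of the two discs contributes the quantity of Lemma \ref{afl}; indeed conjugation by $\Pi$ exchanges the discs and preserves $x$. If $v(x)<0$, we replace $\gamma$ by $\Pi\gamma$, which preserves the symbol and inverts $x$. By Lemma \ref{good},
$$\{\gamma^{-1}(o+o'),\mathcal D\}=-2\,\partial\mathbf O_v(x,\phi'_{\m,v}).$$
This proves the proposition at $v$.

\subsection{Places in $\Sigma$}
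Let $v\in\Sigma$ and $n\in\{r-1,r\}$. Fix a compact open subgroup $K_T^v\subset T(\A^{v\infty})\cap K\cap jKj^{-1}$ such that $T(F)\cap K_T^vU_v^0=1$. Put $C_n=T(F)\bks T(\A^\infty)/K_T^vU_v^n$. By \eqref{tree},
$$\cT_{v,n}Z(1)=\vol(K_T^vU_v^0)\sum_{t\in C_n}\big([\z t\gamma_n]+[\z tj^v\gamma_n]\big).$$
Since $v$ splits in $E$, the Galois group of $F_v$ acts on the index set through $F_v^\times=T_v\to C_n$. Let $L_n/F_v$ be the abelian extension cut out by this map. Its residue degree does not depend on $n$, and the norms of its units lie in $U_v^n$. Its Galois group acts freely on $C_n$. So $\cT_{v,n}Z(1)=\mathrm{Tr}_{L_n/F_v}D_n$, where $D_n$ is a fixed multiple of an integral divisor over $L_n$.

Put $\cT^v=\prod_{v'\ne v}\cT_{\m,v'}$, and let $y_n=s(\theta\cT^vD_n)$, formed with respect to $Z_1$. It is integral, because the reductions are disjoint. After multiplication by the number of points of $\cY$ over the residue field of $L_n$, which is fixed, it lies in the formal group. We have $(\rT(v)-a_v)\theta_1=0$ on $J$, as $f$ and $f_\eta$ have the same eigenvalue at $v$. By \eqref{mu}, this multiple of $y_n$ lies in $\cY^\mu(\OO_{L_n})\otimes_{\Z_p}V$. A fixed multiple of $\rho_v$ is a homomorphism of formal groups over $\OO_v$, so it takes traces to norms. Thus, for a lattice $V$ independent of $\m$,
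$$(Z_1,\cT_{v,n}\cT^vZ_2)_v=N_{L_n/F_v}\,\rho_v(y_n)\in U_v^n\otimes_{\Z_p}V .$$
As $p$ kills $U_v^{r-1}/U_v^r$, the symbol $(Z_1,\cT_\m Z_2)_v$ vanishes in $(F_v^\times/U_v^r)\otimes p^{-1}V$. This completes the proof of Proposition \ref{local}.\qed

\part{Main theorem and consequences}

\section{Proof of the main theorem}

\subsection{Conductors prime to the auxiliary data}
Put $\mathcal E=\prod_{v\in\Sigma}(1-\alpha_v^{-1})^2$. The class of $\cT_\m Z_2$ is $\mathcal E\nu_\n$ times that of $Z_2$. Summing Proposition \ref{local} over $v$ and using Proposition \ref{deriv}, we get
\begin{equation}\label{main}
\mathcal E\,\langle Z_1,\nu_\n Z_2\rangle_\n=-2\,\xi\,L'_\n(f)\quad\text{in }\mathbf G .
\end{equation}
If $L'(f,1)=0$, the left-hand side vanishes by Proposition \ref{complex}. Since $\xi\ne0$, this gives part (1).

Suppose $L'(f,1)\ne0$. By Proposition \ref{complex}, the Heegner point for $E$ has infinite order, and $A(F)$ is infinite. Since $f\ne f_\eta$, the variety $A$ does not acquire complex multiplication over $E$. By the theorem of Kolyvagin and Logachev in the form of \cite[Theorem 3.2]{Ne}, it follows that $A(E)\otimes\Q$ is an $M$-line and that the Tate--Shafarevich group is finite. So $P$ and $Q$ span the $f$-eigenspaces of $A(F)\otimes\C$ and $A^\vee(F)\otimes\C$.

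The $\sigma$-part of $J(F)\otimes\C$ is then spanned by the images of $P$ under homomorphisms $A\to J$. Both height pairings are bilinear and functorial. Hence there is one $\mu\in\C$ such that
$$\langle Z_1,\nu_\n Z_2\rangle_\n=\mu\,\langle Q,\nu_\n P\rangle_\n\ \text{ in }\mathbf G,\qquad\langle Z_1,Z_2\rangle_\infty=\mu\,\langle Q,P\rangle_\infty .$$
Proposition \ref{complex} says that $\mu=-2\xi\mathcal L$. So \eqref{main} gives $L'_\n(f)=\mathcal L\mathcal E\langle Q,\nu_\n P\rangle_\n$ in $\mathbf G$.

\subsection{All conductors}\label{s72}
Write $\n=\n_0\n_1$, where $\n_0$ is supported on the finitely many primes excluded in \S\ref{s31} and $\n_1$ is prime to them. The kernel of $\cG_\n\to\cG_{\n_1}$ is killed by a fixed integer, so it suffices to compare the images of the two sides. By Theorem \ref{A}, the image of $L_\n(f)$ is $L_{\n_1}(f)$ times an element of augmentation $\nu_{\n_0}$. So $L'_\n(f)$ maps to $\nu_{\n_0}L'_{\n_1}(f)$. By construction $\langle Q,\nu_\n P\rangle_\n$ maps to $\nu_{\n_0}\langle Q,\nu_{\n_1}P\rangle_{\n_1}$. The identity in $\mathbf G$ therefore holds with $\n$ unrestricted. This proves Theorem \ref{B}, except for the assertion $\mathcal L\in M$, which is proved in \S\ref{s8}.

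\begin{proof}[Proof of the Corollary]
By Leibniz's rule and Theorem \ref{A},
$$L'_\n(f_{E_0})=L'_\n(f)\cdot\nu_\n(f_\varepsilon)\prod_{v\in\Sigma}\Big(1-\frac{\varepsilon(v)}{\alpha_v}\Big)^2\frac{L(f_\varepsilon,1)}{\Omega_{f_\varepsilon}} .$$
If $L'(f_{E_0},1)=0$, this is $\sim0$ by part (1) or because $L(f_\varepsilon,1)=0$, and $z=0$ by the complex formula. Otherwise $A(E_0)\otimes\Q$ is an $M$-line by \cite{Ne}, so it equals $A(F)\otimes\Q$. We apply part (2) to multiples of $z$ and $z^\vee$.
\end{proof}

\section{Non-vanishing of tame heights}\label{s8}

We work in setting (T). Let $P_0\in A(F)$ have infinite order and lie in the identity component of the N\'eron model. Let $Q_0$ be its image under a polarisation, and put $n_v=|A(k_v)|$.

\begin{lemm}\label{nonvan}
Let $p$ be a large prime such that some element $\gamma_0$ of the Galois group of $F$ acts on $A[p]$ by $-1$. Then there is a set of primes $v$ of positive density for which $\Cl(v)/p$ has order $p$ and is generated by $\langle Q_0,n_vP_0\rangle_v$.
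\end{lemm}

\begin{proof}
Lift $P_0$ to $y\in Y_{Q_0}(F)$. The unramified splittings of $y$ define a fractional ideal $\mathfrak a$. Write $\mathfrak a^h=(b)$, with $h$ the class number, and assume $p\nmid2h$. Let $F_1$ be obtained from $F(\mu_p)$ by adjoining the $p$-th roots of $b$ and of the units. By the Weil pairing, $\gamma_0$ fixes $\mu_p$. After replacing it by its $p$-th power, we may assume that it fixes $F_1$.

The set $p^{-1}y$ is a $\mu_p$-torsor over $p^{-1}P_0$. The element $\gamma_0$ has exactly one fixed point on $p^{-1}P_0$, and it acts on the fibre above that point by a translation.

For large $p$ the Kummer map $\kappa_0\colon\mathrm{Gal}(\overline F/F(A[p]))\to A[p]$ of $P_0$ is surjective, by \cite[Theorem 1.2]{Ri}, whose hypotheses hold by theorems of Faltings and Serre. An element $\gamma$ of this group acts on $Y_{Q_0}[p]$ by $t\mapsto t\pm e(\bar t,\kappa_0\gamma)$, where $e$ is the Weil pairing of the polarisation. As $e$ is alternating, the commutator of $\gamma_1$ and $\gamma_2$ acts on $p^{-1}y$ as translation by $\pm2e(\kappa_0\gamma_1,\kappa_0\gamma_2)\in\mu_p$. Choose a commutator $\gamma_3$ for which this is non-trivial. It fixes $A[p]$, and it fixes $F_1$ because $F_1/F(\mu_p)$ is abelian. One of $\gamma_0$ and $\gamma_3\gamma_0$ then has no fixed point on $p^{-1}y$.

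Let $v$ be a prime, outside a finite set, with that element as Frobenius. Then $p\nmid n_v$, and the reduction $\bar y$ is not divisible by $p$ in $\cY(k_v)$. So $\rho_v(n_vy)=n_v\bar y\in k_v^\times$ is not a $p$-th power. Since $v$ splits in $F_1$, we have $\Cl(v)/p=k_v^\times/k_v^{\times p}$, and $\mathfrak a$ is trivial in this group. The other places contribute $n_v[\mathfrak a]$ to the height, so the height is a generator. Chebotarev's theorem gives the density.
\end{proof}

By a theorem of Serre \cite[Th\'eor\`eme 3]{Wi}, there is an integer $k\ge1$ such that for all $p$ the Galois image on $A[p]$ contains the $k$-th powers of the homotheties. So the lemma applies to all large $p\equiv1\pmod{2k}$. If $A$ is an elliptic curve, with or without complex multiplication, it applies to all large $p$ by \cite{Se}.

It follows that \emph{the family $\langle Q,\nu_\n P\rangle_\n$ of Theorem {\rm\ref{B}(2)} is non-zero in $\mathbf G$}. Indeed, suppose that it vanished. Applying automorphisms of $\C$, the same would hold for every conjugate $f'$ of $f$. Multiply by the algebraic integers $n_v/\nu_v(f')$ and sum over $f'$. As distinct eigenspaces are orthogonal, one integer would kill all the $\langle Q_0,n_vP_0\rangle_v$, contrary to the lemma.

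\begin{proof}[End of the proof of Theorem \ref{B}, and proof of Theorem \ref{C}]
The families $L'_\n(f)$ and $\langle Q,\nu_\n P\rangle_\n$ both lie in the $M$-structure $(\prod\Cl(\n))\otimes M$ of $\mathbf G$. The second is non-zero and the first is $\mathcal L$ times it. Hence $\mathcal L\in M^\times$.

The non-vanishing just proved holds already when $\n$ is restricted to primes. Together with Theorem \ref{B}, this gives part (1) of Theorem \ref{C}. In part (2), each of the two conditions is equivalent to $\mathcal L\,\Omega/\Omega_A=B_A$, where $\mathcal L\in\Q^\times$ is formed with $Q=P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Apply Theorem \ref{B} to $P_0$ and $Q_0$. Take $p$ large, prime to $C$ and to $\mathcal L$, and take $v$ as in Lemma \ref{nonvan}. Then $L'_v(f)$ is non-zero in $\Cl(v)/p$. So the image of $L_v(f)$ in $\Z[\Cl(v)/p]$ is non-zero, and it has augmentation zero. It is therefore non-zero at some character of order $p$, and by conjugation at all of them. By Theorem \ref{A}, $L(A,\chi,1)\ne0$ for these characters. Take for $F'$ the class field of $\Cl(v)/p$.
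\end{proof}

\end{document}
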